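\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}

\title{On squarefree integers $n$ for which $\|\alpha n\|$ is small}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\|t\|$ be the distance from $t$ to the nearest integer. Heath-Brown
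proved in 1984 that, for every irrational $\alpha$ and every $\theta<2/3$,
infinitely many squarefree $n$ satisfy $\|\alpha n\|<n^{-\theta}$. We extend
this to every $\theta<(3+\sqrt3)/6=0.7886\ldots$, and show that the integer
nearest to $\alpha n$ can be taken squarefree as well. For the inhomogeneous
inequality $\|\alpha n+\beta\|<n^{-\theta}$ we obtain every
$\theta<2/(5-\sqrt6)=0.7841\ldots$. For the simultaneous approximation of $s$
real algebraic numbers that, together with $1$, are linearly independent over
$\Q$, we obtain an exponent greater than $0.7734/s$. All three results have
analogues for $k$-free numbers. The proof sieves a generalized arithmetic
progression of good approximations. Small primes are treated by direct
counting. For large primes $p$, a determinant argument places the solutions of
$n=p^2m$ with $p$ in a given residue class on an auxiliary hypersurface, and a
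covering lemma replaces these many hypersurfaces by a polylogarithmic number
of them.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

By Dirichlet's theorem, every irrational number $\alpha$ satisfies
$\|\alpha n\|<1/n$ for infinitely many positive integers $n$. One expects to
lose very little by requiring $n$ to be squarefree: the inequality
\begin{equation}\label{eq:problem}
    \|\alpha n\|<n^{-\theta}
\end{equation}
should have infinitely many squarefree solutions for each $\theta<1$.
Harman~\cite{Harman} and Balog and Perelli~\cite{BalogPerelli} proved this for
$\theta<1/2$. In 1984, Heath-Brown~\cite{HB1984} extended the range to
$\theta<2/3$. His exponent has remained the record; see, for example, the
accounts of approximation with restricted denominators in \cite{Baker} and
\cite{BaierRahaman}.

Baker, Br\"udern and Harman~\cite{BBH} studied the simultaneous inequalities
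$\|\alpha_jn\|<n^{-\theta}$, $1\le j\le s$, for algebraic $\alpha_j$ and
squarefree $n$. Dietmann~\cite{Dietmann2008} improved their result. When
$1,\alpha_1,\ldots,\alpha_s$ are linearly independent over $\Q$, his range is
$\theta<2/(3s)$, which is again two thirds of the Dirichlet exponent.

We go beyond the exponent $2/3$ for every irrational $\alpha$.

\begin{theorem}\label{thm:main}
    Let $\alpha\in\R\setminus\Q$ and let
    \[
        \theta<\frac{3+\sqrt3}{6}=0.7886\ldots.
    \]
    Then there are infinitely many pairs of squarefree integers $\ell,n$,
    with $n\ge1$, such that
    \[
        \left|\alpha-\frac{\ell}{n}\right|<\frac1{n^{1+\theta}}.
    \]
    In particular, \eqref{eq:problem} has infinitely many squarefree
    solutions.
\end{theorem}

This is the simplest case of a result on simultaneous and inhomogeneous
approximation by $k$-free numbers. For integers $k\ge2$ and $s\ge1$, define
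\begin{equation}\label{eq:lambda}
    \rho_s:=\sqrt{\frac{(s+1)(s+2)}2},
    \qquad
    \lambda_{k,s}:=\frac{k-1}{k-(\rho_s-1)/s}.
\end{equation}
Since $1+s/\sqrt2<\rho_s<1+s$, we have
$(k-1)/(k-1/\sqrt2)<\lambda_{k,s}<1$. For squarefree numbers the values are
\[
    \lambda_{2,1}=\frac{3+\sqrt3}6,\qquad
    \lambda_{2,2}=\frac2{5-\sqrt6}=0.7841\ldots,\qquad
    \lambda_{2,s}>\frac{4+\sqrt2}7=0.7734\ldots.
\]
We call $\alpha\in\R^s$ \emph{admissible} if, for every $\varepsilon>0$, there
are arbitrarily large $Y$ such that
\begin{equation}\label{eq:admissible}
    \|h\cdot\alpha\|>Y^{-s-\varepsilon}
    \qquad\text{for all }h\in\Z^s\text{ with }0<\max_j|h_j|\le Y.
\end{equation}
When $s=1$, every irrational number is admissible. For general $s$, a theorem
of Schmidt~\cite{Schmidt} shows that $\alpha$ is admissible whenever its
coordinates are algebraic and $1,\alpha_1,\ldots,\alpha_s$ are linearly
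independent over $\Q$.

\begin{theorem}\label{thm:general}
    Let $k\ge2$ and $s\ge1$, let $\alpha\in\R^s$ be admissible, and let
    $\beta\in\R^s$. Suppose either that $\theta<\lambda_{k,s+1}/s$, or that
    $\beta=0$ and $\theta<\lambda_{k,s}/s$. Then there are infinitely many
    $k$-free positive integers $n$ for which the inequalities
    \begin{equation}\label{eq:general}
        |\alpha_jn+\beta_j-\ell_j|<n^{-\theta}\qquad(1\le j\le s)
    \end{equation}
    have a solution in $k$-free integers $\ell_1,\ldots,\ell_s$.
\end{theorem}

Both theorems come from sieving the values of a linear polynomial whose
coefficients may be much larger than its variables. For a single polynomial
the sieve gives the following asymptotic formula.

\begin{theorem}\label{thm:linear}
    Fix integers $k,r\ge2$ and $\nu\in\{r-1,r\}$, and fix
    $0<\lambda<\lambda_{k,\nu}$. Let $H\ge2$ be an integer, and let
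    \[
        L(u)=a_0+a_1u_1+\cdots+a_ru_r
    \]
    have integer coefficients with $\gcd(a_1,\ldots,a_r)=1$, where $a_0=0$ if
    $\nu=r-1$. Put
    \[
        \cB:=\{1,\ldots,H\}^r,\qquad
        N:=\max(|a_0|,H|a_1|,\ldots,H|a_r|).
    \]
    Suppose that $L$ is injective on $\cB$ and that $H^r\ge N^{1-\lambda}$.
    Then
    \[
        \#\{u\in\cB:L(u)\text{ is $k$-free}\}
        =\frac{H^r}{\zeta(k)}
        +O_{k,r,\lambda}\!\left(\frac{H^r}{\log H}\right).
    \]
\end{theorem}

\medskip\noindent\textbf{Overview of the proof.}
Consider Theorem~\ref{thm:main}. Two consecutive convergents to $\alpha$
generate about $N^{1-\theta}$ integers $n\ll N$ with
$\|\alpha n\|\ll N^{-\theta}$. Those divisible by the square of a small prime
are easy to count (Section~\ref{sec:small}). The task is to show that few of
them have the form $p^2m$ with $p$ large. When $p$ and $m$ are both near
$N^{1/3}$, even a bound of one solution for each $p$ suffices only if
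$\theta\le2/3$. We therefore have to show that most primes do not occur at all.

In Section~\ref{sec:large} we sort the solutions by the residue class of $p$
modulo an integer $Q$. Once $Q$ is slightly larger than
$N^{(1-(\sqrt3-1)\theta)/2}$, the solutions in each class lie on a
hypersurface of bounded degree. This value of $Q$ is smaller than
$N^{1-\theta}$ exactly when $\theta<(3+\sqrt3)/6$. Our estimate for the number
of solutions on one hypersurface saves only a small power, so it cannot be
summed over the $Q$ classes. Instead we use the fact that hypersurfaces exist
for \emph{every} large modulus. Lemma~\ref{lem:cover} deduces from this that a
polylogarithmic number of them account for all but $QN^{\varepsilon}$ of the
primes. Section~\ref{sec:proof} assembles these estimates, and
Appendix~\ref{app:sums} contains the calculation that produces $\rho_s$.

The determinant method is due to Bombieri and Pila~\cite{BombieriPila}, and we
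use features of both the $p$-adic and the approximate versions developed by
Heath-Brown~\cite{HB2002,HB2009}. Our monomials contain additional powers of
one variable, a device familiar from the work of Boneh and
Durfee~\cite{BonehDurfee} on small roots of congruences. The idea of comparing
auxiliary hypersurfaces for moduli that differ by one prime factor is due to
Salberger~\cite{Salberger}. The proof of Lemma~\ref{lem:cover} combines a
linear-algebra form of that idea with the count of congruent pairs from
Gallagher's larger sieve~\cite{Gallagher}.

We do not reach the expected range $\theta<1$ in \eqref{eq:problem}. The
restriction on $\theta$ comes from Lemma~\ref{lem:det} alone; the other steps
apply for every $\theta<1$.

\section{Notation and Conventions}\label{sec:notation}

An integer is $k$-free if it is not divisible by the $k$th power of any prime.
Thus negative integers may be $k$-free, while $0$ is not. The letters $p$ and
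$q$ are reserved for primes. We write $|v|$ for the maximum norm of a vector,
and $|\cS|$ or $\#\cS$ for the cardinality of a finite set. For a multi-index
$j\in\Z_{\ge0}^\nu$ we put $|j|_1=j_1+\cdots+j_\nu$ and
$\ell^j=\ell_1^{j_1}\cdots\ell_\nu^{j_\nu}$. A \emph{hyperplane} of $\Q^R$ is
a linear subspace of dimension $R-1$. The parameters on which implied
constants may depend are shown as subscripts or announced where they are
fixed. They never include the coefficients of $L$. The main symbols are listed
in Table~\ref{tab:notation}.

\begin{table}[ht]
\centering
\small
\begin{tabular}{ll}
\hline
Symbol & Meaning\\
\hline
$\|t\|$ & $\min_{n\in\Z}|t-n|$\\
$\rho_s,\ \lambda_{k,s}$ & the constants in \eqref{eq:lambda}\\
$\cB$ & the box $\{1,\ldots,H\}^r$\\
$L,\ N$ & a linear polynomial and its size, Theorem~\ref{thm:linear}\\
$\nu$ & $r$ in general; may be $r-1$ when $L$ is homogeneous\\
$\cA_p$ & $\{u\in\cB:L(u)\ne0,\ p^k\mid L(u)\}$, Section~\ref{sec:large}\\
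$\cI,\ S_1,S_2,S_3$ & a set of exponents and three sums over it,
    Section~\ref{sec:large}\\
\hline
\end{tabular}
\caption{Principal symbols.}
\label{tab:notation}
\end{table}

\section{Some Standard Inputs}\label{sec:inputs}

We need a bound for integer points on plane curves and two facts from the
geometry of numbers. The first two of these inputs are used in
Section~\ref{sec:large}, and the third in Section~\ref{sec:proof}.

\begin{theorem}[Browning and Heath-Brown {\cite[Theorem~1]{BHB}}]
\label{thm:curves}
    Let $g\in\Z[x_1,x_2]$ be irreducible over $\Q$ and of degree at most
    $\Delta$, and let $B_1,B_2\ge2$. Let $T$ be the maximum of
    $B_1^{e_1}B_2^{e_2}$ over the monomials $x_1^{e_1}x_2^{e_2}$ occurring in
    $g$. Then, for every $\varepsilon>0$, the number of integer zeros of $g$
    with $|x_1|\le B_1$ and $|x_2|\le B_2$ is
    \[
        \ll_{\Delta,\varepsilon}\max(B_1,B_2)^\varepsilon
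        \exp\left(\frac{\log B_1\log B_2}{\log T}\right).
    \]
\end{theorem}

This affine formulation is recorded in \cite[Section~2]{Dietmann2012}. We use
it through the following consequence.

\begin{corollary}\label{cor:curves}
    Let $2\le H\le X\le H^C$. Let $g\in\Q[x,t]$ be irreducible over $\Q$ and
    of degree at most $\Delta$, and suppose that some monomial occurring in
    $g$ is divisible by $x^2$ or by $xt$. Then $g$ has
    $O_{\Delta,C}(H^{1-1/(2C+2)})$ integer zeros with $|x|\le X$ and
    $|t|\le H$.
\end{corollary}

\begin{proof}
    Clear denominators and apply Theorem~\ref{thm:curves} with $B_1=X$ and
    $B_2=H$. Since $T\ge XH$, the exponential factor is at most
    $H^{\log X/\log(XH)}\le H^{1-1/(C+1)}$. Now take
    $\varepsilon=1/(2C(C+1))$.
\end{proof}

\begin{lemma}[see {\cite[Ch.~VIII]{Cassels}} and \cite{BHW}]\label{lem:minima}
    Let $\Lambda\subset\R^r$ be a lattice of rank $r$, with successive minima
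    $\mu_1\le\cdots\le\mu_r$ for the maximum norm. Then
    $\mu_1\cdots\mu_r\asymp_r\det\Lambda$, and for every $H>0$,
    \[
        \#\{v\in\Lambda:|v|\le H\}\ll_r
        \prod_{i=1}^r\left(1+\frac H{\mu_i}\right).
    \]
\end{lemma}

\begin{lemma}\label{lem:basis}
    Let $\alpha\in\R^s$, $\varepsilon>0$ and $Y\ge1$ satisfy
    \eqref{eq:admissible}. Then $\Z\times\Z^s$ has a basis whose members
    $(n,\ell)$ all satisfy
    \[
        0\le n\ll_sY^{s+\varepsilon},\qquad |n\alpha-\ell|\ll_s1/Y.
    \]
\end{lemma}

\begin{proof}
    Let $\cC\subset\R\times\R^s$ be the symmetric convex body defined by
    $|n|\le Y^{s+\varepsilon}$ and $|n\alpha-\ell|\le1/Y$. For a nonzero
    $(h_0,h)\in\Z\times\Z^s$ we have
    \[
        \max_{(n,\ell)\in\cC}|h_0n+h\cdot\ell|
        =Y^{s+\varepsilon}|h_0+h\cdot\alpha|+\frac1Y\sum_{j=1}^s|h_j|\ge1.
    \]
    The inequality is clear if $h=0$ or $|h|>Y$, and otherwise follows from
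    \eqref{eq:admissible}. Hence the first minimum of the polar body of $\cC$
    is at least $1$. By Mahler's transference theorem
    \cite[Ch.~VIII]{Cassels}, the product of this minimum and the last
    minimum of $\cC$ is at most $(s+1)!$. Thus $(s+1)!\,\cC$ contains $s+1$
    independent integer points. It follows that a dilate of $\cC$ by $O_s(1)$
    contains a basis of $\Z^{s+1}$ \cite[Ch.~V]{Cassels}. Changing signs
    makes the first coordinates nonnegative.
\end{proof}

\section{A Covering Lemma for Residue Classes}\label{sec:cover}

Let $\cS$ be a finite set of integers, and suppose that a nonzero vector
$v(d)\in\Q^R$ is attached to each $d\in\cS$. We say that a subset of $\cS$ is
\emph{$(T,Z)$-covered} if there are at most $T$ hyperplanes whose union
contains $v(d)$ for all but at most $Z$ of its elements $d$. By a
\emph{class of $\cS$ modulo $Q$} we mean the intersection of $\cS$ with a
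residue class modulo $Q$. In Section~\ref{sec:large}, every class to a large
modulus will be covered by one hyperplane. The next lemma turns this into a
covering of the whole set.

\begin{lemma}\label{lem:cover}
    Let $R\ge2$ and $\tau\ge1$ be integers, and let $X\ge3$ and
    $2\le P\le X$. Let $\cS\subseteq[1,X]\cap\Z$ and
    $v:\cS\to\Q^R\setminus\{0\}$. Suppose that, for every integer
    $Q\ge P^\tau$, each class of $\cS$ modulo $Q$ is $(1,0)$-covered. Then
    $\cS$ is $(T,Z)$-covered with
    \[
        T\ll_{R,\tau}(\log X)^{2\tau},\qquad
        Z\ll_{R,\tau}P^{\tau+R}(\log X)^{2\tau R}.
    \]
\end{lemma}

The proof removes one prime factor from the modulus at a time, by means of the
following statement.

\begin{lemma}\label{lem:step}
    Let $R\ge2$, $X\ge3$, $2\le P\le X$ and $T,Z\ge1$. Let $\cS$ be a set of
    integers in an interval of length $X$, and let
    $v:\cS\to\Q^R\setminus\{0\}$. Suppose that, for every prime
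    $q\in(P,2P]$, each class of $\cS$ modulo $q$ is $(T,Z)$-covered. Then
    $\cS$ is $(T',Z')$-covered with
    \[
        T'\ll_RT(\log X)^2,\qquad Z'=8RPZ+4RP(3PT)^{R-1}.
    \]
\end{lemma}

\begin{proof}
    Implied constants in this proof depend only on $R$. Let $\cT\subseteq\cS$
    be any subset with $|\cT|\ge Z'$, and put
    \[
        K:=\max_W\#\{d\in\cT:v(d)\in W\},
    \]
    where $W$ runs over all hyperplanes. We shall prove that
    \begin{equation}\label{eq:popular}
        K\gg\frac{|\cT|}{T\log X}.
    \end{equation}
    This suffices. Starting from $\cT=\cS$, we repeatedly remove the elements
    belonging to a hyperplane that attains $K$. Since $|\cS|\le X+1$, fewer
    than $Z'$ elements remain after $O(T(\log X)^2)$ removals.

    Let $\cP$ be the set of primes in $(P,2P]$, so that
    $|\cP|\asymp P/\log P$. For $q\in\cP$ and $a\bmod q$, fix a family
    $\cH_{q,a}$ of at most $T$ hyperplanes that covers the class $a$ with at
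    most $Z$ exceptions. If $d\equiv a\pmod q$, let $W_q(d)$ be a member of
    $\cH_{q,a}$ containing $v(d)$. When there is no such member, we put
    $W_q(d)=\Q^R$ and call the pair $(d,q)$ \emph{exceptional}. For each $q$
    there are at most $2PZ$ exceptional pairs, and the function $W_q$ takes
    at most $2PT+1\le3PT$ values.

    \smallskip\noindent
    \emph{Step 1: intersecting hyperplanes.}
    For $d\in\cT$ and $(q_1,\ldots,q_R)\in\cP^R$, put $V_0(d)=\Q^R$ and
    \[
        V_j(d):=W_{q_1}(d)\cap\cdots\cap W_{q_j}(d)\qquad(1\le j\le R).
    \]
    These subspaces decrease, and all of them contain $v(d)\ne0$. Hence
    $V_j(d)=V_{j+1}(d)$ for some $0\le j<R$, which means that
    $V_j(d)\subseteq W_{q_{j+1}}(d)$. By averaging over $d$ and
    $q_1,\ldots,q_R$, we can fix $j<R$ and $q_1,\ldots,q_j$ in such a way
    that $V(d):=V_j(d)$ satisfies
    \begin{equation}\label{eq:contained}
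        V(d)\subseteq W_q(d)
    \end{equation}
    for at least $|\cT||\cP|/R$ pairs $(d,q)\in\cT\times\cP$.

    Partition $\cT$ into cells $\Gamma$ according to the value $V_\Gamma$ of
    $V(d)$. There are at most $(3PT)^{R-1}$ cells. Call a cell \emph{large}
    if $|\Gamma|\ge P$. Since $|\cT|\ge Z'$, at most $|\cT||\cP|/(4R)$ pairs
    are exceptional, and at most $|\cT||\cP|/(4R)$ pairs have $d$ outside the
    large cells. So at least $|\cT||\cP|/(2R)$ pairs satisfy
    \eqref{eq:contained}, are not exceptional, and have $d$ in a large cell.

    From now on $\Gamma$ runs over the large cells and $q$ over $\cP$. Let
    $\Omega(\Gamma,q)$ be the set of residues $a\bmod q$ for which some
    member of $\cH_{q,a}$ contains $V_\Gamma$, and put
    $f(\Gamma,q,a):=\#\{d\in\Gamma:d\equiv a\pmod q\}$. We have shown that
    \begin{equation}\label{eq:first}
        \sum_{\Gamma}\sum_q\sum_{a\in\Omega(\Gamma,q)}f(\Gamma,q,a)
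        \ge\frac{|\cT||\cP|}{2R}.
    \end{equation}

    \smallskip\noindent
    \emph{Step 2: two upper bounds.}
    The difference of two distinct elements of $\cS$ has at most
    $\log X/\log P$ prime factors in $\cP$. For a large cell we also have
    $|\cP|\ll|\Gamma|/\log P$. Counting pairs of congruent elements of
    $\Gamma$ therefore gives
    \[
        \sum_q\sum_{a\bmod q}f(\Gamma,q,a)^2
        \le|\cP||\Gamma|+|\Gamma|^2\frac{\log X}{\log P}
        \ll|\Gamma|^2\frac{\log X}{\log P},
    \]
    and so
    \begin{equation}\label{eq:second}
        \sum_\Gamma\sum_q\sum_{a\bmod q}\frac{f(\Gamma,q,a)^2}{|\Gamma|}
        \ll|\cT|\frac{\log X}{\log P}.
    \end{equation}
    Next, a hyperplane containing $V_\Gamma$ contains $v(d)$ for every
    $d\in\Gamma$. As the cells are disjoint, we obtain
    \begin{equation}\label{eq:third}
        \sum_\Gamma\sum_q\sum_{a\in\Omega(\Gamma,q)}|\Gamma|
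        \le\sum_q\sum_{a\bmod q}\ \sum_{W\in\cH_{q,a}}\
        \sum_{\Gamma:\,V_\Gamma\subseteq W}|\Gamma|
        \le2PT|\cP|K.
    \end{equation}

    \smallskip\noindent
    \emph{Step 3: comparison.}
    By the Cauchy--Schwarz inequality, the square of the left-hand side of
    \eqref{eq:first} is at most the product of the left-hand sides of
    \eqref{eq:second} and \eqref{eq:third}. Thus
    \[
        |\cT|^2|\cP|^2\ll|\cT|\frac{\log X}{\log P}\,PT|\cP|K.
    \]
    Since $|\cP|\gg P/\log P$, this is \eqref{eq:popular}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cover}]
    We show by induction on $i=0,1,\ldots,\tau$ that, for every integer
    $Q\ge P^{\tau-i}$, each class of $\cS$ modulo $Q$ is $(T_i,Z_i)$-covered,
    where
    \[
        1\le T_i\ll_{R,i}(\log X)^{2i},\qquad
        1\le Z_i\ll_{R,i}P^{i+R}(\log X)^{2iR}.
    \]
    For $i=0$ the hypothesis allows $T_0=Z_0=1$. Assume the assertion for
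    some $i<\tau$, and consider a class $a$ modulo $Q\ge P^{\tau-i-1}$. Write
    its elements as $d=a+Qd'$ and attach the vector $v(d)$ to $d'$. The
    integers $d'$ lie in an interval of length $X$. For a prime $q>P$, fixing
    $d'$ modulo $q$ amounts to fixing $d$ modulo $Qq\ge P^{\tau-i}$. Hence
    Lemma~\ref{lem:step} applies to the integers $d'$, and gives
    \[
        T_{i+1}\ll_RT_i(\log X)^2,\qquad
        Z_{i+1}\ll_RPZ_i+P^RT_i^{R-1}.
    \]
    This completes the induction. The lemma is the case $i=\tau$, $Q=1$.
\end{proof}

\section{Large Divisor Estimates}\label{sec:large}

In this section we assume the hypotheses of Theorem~\ref{thm:linear}, and
constants may depend on $k,r,\nu$ and $\lambda$. For a prime $p$, put
\[
    \cA_p:=\{u\in\cB:L(u)\ne0,\ p^k\mid L(u)\}.
\]
Our aim is the following bound.

\begin{theorem}\label{thm:large}
    There is a constant $c>0$, depending only on $k,r,\nu$ and $\lambda$,
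    such that
    \[
        \sum_{p>\sqrt H}|\cA_p|\ll H^{r-c}.
    \]
\end{theorem}

We begin with two observations. Put $X:=(r+1)N$, so that $|L(u)|\le X$ on
$\cB$. Since $H\le N\le H^{r/(1-\lambda)}$, there is a constant $C$ with
$H\le X\le H^C$. Consequently
\begin{equation}\label{eq:fewprimes}
    \#\{p>\sqrt H:p\mid n\}\le2C\qquad(n\in\Z,\ 0<|n|\le X).
\end{equation}
Secondly, each prime $p$ fails to divide some $a_i$ with $i\ge1$. On fixing
the variables other than $u_i$, we find that
\begin{equation}\label{eq:oneprime}
    \#\{u\in\cB:p^k\mid L(u)\}\le H^{r-1}\left(1+\frac H{p^k}\right).
\end{equation}

We now choose the exponents that will appear in our determinants. Write
$\rho=\rho_\nu$. For a positive integer $E$, let
\[
    \cI:=\bigl\{(i,j)\in\Z_{\ge0}\times\Z_{\ge0}^\nu:
    |j|_1\le E,\ i\le\lfloor kE/\rho\rfloor+k(E-|j|_1)\bigr\},
\]
and put
\[
    S_1:=\sum_{(i,j)\in\cI}i,\qquad
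    S_2:=\sum_{(i,j)\in\cI}(E-|j|_1),\qquad
    S_3:=\sum_{(i,j)\in\cI}|j|_1.
\]
The following calculation is carried out in Appendix~\ref{app:sums}.

\begin{lemma}\label{lem:sums}
    As $E\to\infty$, we have $S_2/S_1\to1/k$ and $S_3/S_1\to(\rho-1)/k$.
\end{lemma}

Define the positive constant $\eta$ by
\[
    3\eta:=\frac{k-1}{k}\left(1-\frac{\lambda}{\lambda_{k,\nu}}\right).
\]

\begin{lemma}\label{lem:det}
    There are integers $R,\Delta\ge2$, depending only on $k,r,\nu,\lambda$,
    and linearly independent polynomials
    $\Phi_1,\ldots,\Phi_R\in\Z[x,u_1,\ldots,u_r]$ of degree at most $\Delta$,
    one of which is a power of $L$, such that the following holds when $H$ is
    sufficiently large. Let $D\ge1$, and let $Q\ge H^rN^{-2\eta}$ be an
    integer. Let $p_1,\ldots,p_R\in(D,2D]$ be primes that are congruent to
    one another modulo $Q$, and let $u^{(h)}\in\cA_{p_h}$ for $1\le h\le R$.
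    Then
    \begin{equation}\label{eq:vanish}
        \det\bigl(\Phi_l(p_h,u^{(h)})\bigr)_{1\le h,l\le R}=0.
    \end{equation}
\end{lemma}

\begin{proof}
    \emph{Step 1: two systems of coordinates.}
    Put $y:=u$ if $\nu=r-1$, and $y:=(1,u)$ if $\nu=r$. In both cases $y$ has
    $\nu+1$ coordinates, and $L(u)=\sum_ia_iy_i$ is a linear form in $y$ with
    coprime coefficients. Here the coordinate $1$, if present, has index $0$.
    Put $H_0=1$ and $H_i=H$ for $i\ge1$. Then $|y_i|\le H_i$ for $u\in\cB$,
    the product of the $H_i$ is $H^r$, and $N=\max_i|a_i|H_i$.

    Write $n(y)=\sum_ia_iy_i$, and choose integral linear forms
    $\ell=(\ell_1,\ldots,\ell_\nu)$ such that $y\mapsto(n,\ell)$ has
    determinant $\pm1$. Next choose $i_0$ with $|a_{i_0}|H_{i_0}=N$, put
    \[
        \delta:=(H^r/N)^{1/\nu},
    \]
    and let $w=(w_1,\ldots,w_\nu)$ consist of the real linear forms
    $\delta y_i/H_i$ with $i\ne i_0$. Then $|w|\le\delta$ for $u\in\cB$. The
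    map $y\mapsto(n,w)$ has determinant $\pm N\delta^\nu/H^r=\pm1$. Comparing
    the two systems, we find that
    \begin{equation}\label{eq:w}
        w=A\ell+nb
    \end{equation}
    for some $b\in\R^\nu$ and some real matrix $A$ with $\det A=\pm1$.

    \smallskip\noindent
    \emph{Step 2: the polynomials.}
    Let $E$ be a large integer, to be fixed in Step~5, and let $R=|\cI|$. For
    $\Phi_1,\ldots,\Phi_R$ we take
    \[
        x^{i+k|j|_1}\,n(y)^{E-|j|_1}\,\ell(y)^j\qquad((i,j)\in\cI),
    \]
    regarded as polynomials in $x$ and $u$. They are distinct monomials in
    $x,n,\ell$, so they are linearly independent as polynomials in $x$ and
    $y$. Each is homogeneous of degree $E$ in $y$, so they remain independent
    when $y_0$ is set equal to $1$. The index $(0,0)$ gives $L^E$.

    Write $L(u^{(h)})=p_h^km_h$, so that $m_h$ is an integer with
    $|m_h|\le X/D^k$. Let $\ell^{(h)}$ and $w^{(h)}$ be the values of $\ell$
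    and $w$ at $u^{(h)}$. Dividing the $h$th row in \eqref{eq:vanish} by
    $p_h^{kE}$ leaves the integer
    \[
        \Theta:=\det\bigl(f_{i,j}(p_h,m_h,\ell^{(h)})\bigr)_{h,(i,j)},
        \qquad f_{i,j}(x,m,\ell):=x^im^{E-|j|_1}\ell^j.
    \]
    We must show that $\Theta=0$.

    \smallskip\noindent
    \emph{Step 3: divisibility.}
    For fixed $j$, the permitted values of $i$ form an initial segment of
    $\Z_{\ge0}$. Replacing $x^i$ by $(x-p_1)^i$ in every $f_{i,j}$ is
    therefore a unitriangular operation on the columns, and does not change
    $\Theta$. After this operation, the column $(i,j)$ is divisible by $Q^i$.
    Hence
    \begin{equation}\label{eq:divisible}
        Q^{S_1}\mid\Theta.
    \end{equation}

    \smallskip\noindent
    \emph{Step 4: size.}
    Return to the original columns, and consider the real polynomials
    \[
        g_{i,j}(x,m,\ell):=x^im^{E-|j|_1}(A\ell+x^kmb)^j\qquad((i,j)\in\cI).
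    \]
    In the expansion of $g_{i,j}$, a term that takes $e$ factors from
    $x^kmb$ is a constant multiple of $f_{i+ke,j'}$ with $|j'|_1=|j|_1-e$.
    The definition of $\cI$ shows that $(i+ke,j')\in\cI$. So the $g_{i,j}$
    are linear combinations of the $f_{i,j}$, and the transition matrix is
    block triangular when the indices are ordered by $|j|_1$. The terms with
    $e=0$ give one diagonal block for each pair of values of $i$ and $|j|_1$.
    Each such block is a symmetric power of $A$, so its determinant is a
    power of $\det A=\pm1$.

    We may thus compute $|\Theta|$ using the $g_{i,j}$ in place of the
    $f_{i,j}$. By \eqref{eq:w}, the entries then become
    $p_h^i\,m_h^{E-|j|_1}(w^{(h)})^j$. It follows that
    \begin{equation}\label{eq:size}
        |\Theta|\le R!\,(2D)^{S_1}(X/D^k)^{S_2}\delta^{S_3}.
    \end{equation}

    \smallskip\noindent
    \emph{Step 5: the choice of $E$.}
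    Suppose that $\Theta\ne0$. Then \eqref{eq:divisible} and \eqref{eq:size}
    give
    \[
        Q\le2\,R!\,D^{1-kS_2/S_1}X^{S_2/S_1}\delta^{S_3/S_1}.
    \]
    We have $1\le D\le X=(r+1)N$ and $N^{-1}\le\delta\le N^r$. By
    Lemma~\ref{lem:sums}, we can therefore fix $E$, in terms of
    $k,r,\nu,\lambda$ only, so that the last inequality implies
    \begin{equation}\label{eq:Qbound}
        Q\ll(N\delta^{\rho-1})^{1/k}N^{\eta/2}.
    \end{equation}
    Write $H^r=N^{1-\lambda'}$, so that $\lambda'\le\lambda$ and
    $\delta=N^{-\lambda'/\nu}$. By \eqref{eq:lambda},
    \[
        (1-\lambda')-\frac1k\left(1-\frac{(\rho-1)\lambda'}{\nu}\right)
        =\frac{k-1}{k}\left(1-\frac{\lambda'}{\lambda_{k,\nu}}\right)
        \ge3\eta.
    \]
    Hence $(N\delta^{\rho-1})^{1/k}\le H^rN^{-3\eta}$, and \eqref{eq:Qbound}
    gives $Q\ll H^rN^{-5\eta/2}$. For large $H$ this contradicts
    $Q\ge H^rN^{-2\eta}$.
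\end{proof}

Next we show that one hypersurface accounts for few solutions. No bound on its
coefficients is needed.

\begin{lemma}\label{lem:hyper}
    Put $c_1:=1/(2C+2)$. Let $F\in\Q[x,u_1,\ldots,u_r]$ be nonzero and of
    degree at most $\Delta$. Then
    \[
        \#\{(p,u):p>\sqrt H,\ u\in\cA_p,\ F(p,u)=0\}\ll_\Delta H^{r-c_1}.
    \]
\end{lemma}

\begin{proof}
    Constants in this proof may also depend on $\Delta$. After renumbering,
    we may assume that $a_r\ne0$. By \eqref{eq:fewprimes} and
    \eqref{eq:oneprime}, the primes $p>\sqrt H$ dividing $a_r$ contribute
    $O(H^{r-1})$ pairs. We discard them.

    Write $u=(u',t)$ with $t=u_r$. A nonzero polynomial of bounded degree in
    $r-1$ variables has $O(H^{r-2})$ zeros in $\{1,\ldots,H\}^{r-1}$. Hence
    $F(x,u',t)$ vanishes identically in $x$ and $t$ for only $O(H^{r-2})$
    values of $u'$. By \eqref{eq:fewprimes}, these contribute $O(H^{r-1})$
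    pairs.

    Fix any other $u'$, and write $L(u',t)=a+a_rt$. The polynomial
    $F(x,u',t)$ has at most $\Delta$ irreducible factors $g\in\Q[x,t]$. It is
    enough to show that each of them has $O(H^{1-c_1})$ zeros $(p,t)$ with
    $t$ an integer and
    \[
        1\le t\le H,\qquad p>\sqrt H,\qquad p\nmid a_r,\qquad
        p^k\mid a+a_rt,\qquad a+a_rt\ne0.
    \]
    There are four cases.

    If $g$ does not involve $x$, there are $O(1)$ values of $t$. Each gives
    $O(1)$ primes, by \eqref{eq:fewprimes}.

    If $g$ does not involve $t$, there are $O(1)$ values of $p$. Each
    determines $t$ modulo $p^k>H$, and so gives at most one pair.

    If some monomial of $g$ is divisible by $x^2$ or $xt$, we apply
    Corollary~\ref{cor:curves}, noting that $p\le X$.

    In the remaining case, $g$ is a constant multiple of $x-G(t)$, where
    $G\in\Q[t]$ is nonconstant. Write
    \[
        \frac{a+a_rt}{G(t)^k}=\frac{U(t)}{V(t)}
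    \]
    with coprime $U,V\in\Q[t]$. Since $\deg G^k\ge2$, the polynomial $V$ is
    nonconstant. At each zero under consideration, $G(t)=p\ne0$, and the
    integer $m=(a+a_rt)/p^k$ satisfies $|m|\le X$ and $mV(t)-U(t)=0$. The
    polynomial $xV(t)-U(t)$ is irreducible, has bounded degree, and contains
    a monomial divisible by $xt$. By Corollary~\ref{cor:curves} there are
    $O(H^{1-c_1})$ values of $t$, and each determines $p$.
\end{proof}

The results so far will bound the number of primes for which $\cA_p$ is
nonempty. The last lemma deals with those for which it is large. It uses
lattices in a way that is standard for power-free values; compare
Greaves~\cite{Greaves}.

\begin{lemma}\label{lem:mult}
    For every $K\ge1$,
    \[
        \sum_{\substack{p>\sqrt H\\|\cA_p|>K}}|\cA_p|
        \ll H^{r-1/2}+H^rK^{-1/(r-1)}.
    \]
\end{lemma}

\begin{proof}
    Put $L_0(v):=a_1v_1+\cdots+a_rv_r$ and
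    $\Lambda_p:=\{v\in\Z^r:p^k\mid L_0(v)\}$. This lattice has determinant
    $p^k$; let $\mu_1\le\cdots\le\mu_r$ be its successive minima. The
    difference of two points of $\cA_p$ is a vector $v\in\Lambda_p$ with
    $|v|<H$. For each prime in the sum we therefore have $\mu_1<H$, and
    Lemma~\ref{lem:minima} gives
    \[
        |\cA_p|\ll\prod_{i=1}^r\left(1+\frac H{\mu_i}\right).
    \]
    If $\mu_r\le H$, then $|\cA_p|\ll H^r/p^k$. Such primes contribute
    $O(H^{r-1/2})$ in total.

    If $\mu_r>H$, choose $v\in\Lambda_p$ with $|v|=\mu_1$. Then
    $K<|\cA_p|\ll(H/|v|)^{r-1}$, so that $|v|\le V$ for some
    $V\ll HK^{-1/(r-1)}$ independent of $p$. Since $0<|v|<H$, the vector $v$
    is a difference of two distinct points of $\cB$. As $L$ is injective on
    $\cB$, we have $0<|L_0(v)|\le X$. By \eqref{eq:fewprimes}, each $v$ is
    chosen for $O(1)$ primes. The primes with $\mu_r>H$ therefore contribute
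    \[
        \ll\sum_{\substack{v\in\Z^r\\0<|v|\le V}}
        \left(\frac H{|v|}\right)^{r-1}
        \ll H^{r-1}V\ll H^rK^{-1/(r-1)}.\qedhere
    \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
    We may assume that $H$ is large. For $D\ge\sqrt H$, let $\cS$ be the set
    of primes $p\in(D,2D]$ with $\cA_p\ne\emptyset$, so that
    $\cS\subseteq[1,X]$. Choose one point $u(p)\in\cA_p$ for each $p\in\cS$.
    With the polynomials of Lemma~\ref{lem:det}, put
    \[
        v(p):=\bigl(\Phi_1(p,u(p)),\ldots,\Phi_R(p,u(p))\bigr)\in\Q^R.
    \]
    This vector is nonzero, because one coordinate is a power of $L(u(p))$.

    Let $P:=N^{\eta/(R+1)}$, so that $2\le P\le X$. Put
    $Q_0:=H^rN^{-2\eta}$. Since $\lambda_{k,\nu}<1$, we have
    $3\eta<1-\lambda$, and hence $1<Q_0\le N^r$. Let $\tau$ be the least
    integer with $P^\tau\ge Q_0$. Then $1\le\tau\ll1$ and
    \[
        P^{\tau+R}\le Q_0P^{R+1}=H^rN^{-\eta}\le H^{r-\eta}.
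    \]
    If $Q\ge P^\tau$, Lemma~\ref{lem:det} shows that no class of $\cS$ modulo
    $Q$ supplies $R$ linearly independent vectors $v(p)$. Each such class is
    therefore $(1,0)$-covered. By Lemma~\ref{lem:cover}, the set $\cS$ is
    $(T,Z)$-covered with
    \[
        T\ll(\log H)^{O(1)},\qquad Z\ll H^{r-\eta}(\log H)^{O(1)}.
    \]

    The condition that $v(p)$ lies in a given hyperplane reads
    $F(p,u(p))=0$, where $F$ is a nontrivial linear combination of the
    $\Phi_l$. By linear independence, $F\ne0$. Lemma~\ref{lem:hyper} shows
    that $O(H^{r-c_1})$ primes satisfy this condition. Hence
    \[
        |\cS|\ll(H^{r-c_1}+H^{r-\eta})(\log H)^{O(1)}.
    \]
    Put $c_2:=\min(c_1,\eta)/3$. Summing over the $O(\log H)$ dyadic ranges
    that meet $(\sqrt H,X]$, we obtain
    \[
        \#\{p>\sqrt H:\cA_p\ne\emptyset\}\ll H^{r-2c_2}.
    \]
    The primes with $|\cA_p|\le H^{c_2}$ therefore contribute $O(H^{r-c_2})$
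    to the sum in the theorem. By Lemma~\ref{lem:mult}, the other primes
    contribute $O(H^{r-1/2}+H^{r-c_2/(r-1)})$. We may take $c=c_2/(r-1)$.
\end{proof}

\section{Small Divisor Estimates}\label{sec:small}

The primes up to $\sqrt H$ can be treated without any assumption on the size
of the coefficients. We sieve several polynomials at once, since
Theorem~\ref{thm:general} requires the numerators to be $k$-free too.

\begin{lemma}\label{lem:small}
    Let $k,H\ge2$ and $1\le g\le r$ be integers. Let $L_1,\ldots,L_g$ be
    linear polynomials in $r$ variables with integer coefficients, whose
    linear parts are $g$ distinct rows of a matrix in $\mathrm{GL}_r(\Z)$.
    Then the number of $u\in\cB$ such that $p^k\nmid L_i(u)$ for all $i\le g$
    and all $p\le\sqrt H$ is
    \[
        \frac{H^r}{\zeta(k)^g}+O_{k,r}\!\left(\frac{H^r}{\log H}\right).
    \]
\end{lemma}

\begin{proof}
    We may assume that $H$ is large. Put $z:=\log H/(2k\log4)$ and
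    $\Pi:=\prod_{p\le z}p^k$, so that $\Pi\le4^{kz}=\sqrt H$. The map
    $(L_1,\ldots,L_g)$ from $(\Z/\Pi\Z)^r$ to $(\Z/\Pi\Z)^g$ is surjective,
    and its fibres have equal size. Each residue class modulo $\Pi$ contains
    $(H/\Pi)^r(1+O(H^{-1/2}))$ points of $\cB$. Hence the number of $u$ that
    survive the primes $p\le z$ is
    \[
        H^r\prod_{p\le z}\left(1-\frac1{p^k}\right)^g+O(H^{r-1/2})
        =\frac{H^r}{\zeta(k)^g}+O\!\left(\frac{H^r}{z}\right).
    \]
    The bound \eqref{eq:oneprime} applies to each $L_i$, since its linear
    part has coprime coefficients. The number of further points removed by
    the primes $z<p\le\sqrt H$ is thus
    \[
        \ll\sum_{z<p\le\sqrt H}\left(H^{r-1}+\frac{H^r}{p^k}\right)
        \ll\frac{H^r}{z}.\qedhere
    \]
\end{proof}

\section{Proofs of the Main Theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
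    Assume that $H\ge4$, and apply Lemma~\ref{lem:small} with $g=1$ and
    $L_1=L$. Every $u$ for which $L(u)$ is $k$-free is counted there. Any
    other point counted there has $L(u)\ne0$, and so lies in $\cA_p$ for some
    $p>\sqrt H$. By Theorem~\ref{thm:large}, there are $O(H^{r-c})$ such
    points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
    We may assume that $\theta>0$. Put $r:=s+1$. By hypothesis, we can choose
    $\nu\in\{r-1,r\}$ such that $s\theta<\lambda_{k,\nu}$, with $\beta=0$ if
    $\nu=r-1$. Fix numbers $\kappa$ and $\lambda$ with
    $s\theta<\kappa<\lambda<\lambda_{k,\nu}$, and put
    \[
        \sigma:=\frac{s(1-\kappa)}{s+\kappa}\in(0,1).
    \]
    Then $r\sigma=(1-\kappa)(s+\sigma)$ and $1-\sigma=(\kappa/s)(s+\sigma)$.
    We can therefore fix $\varepsilon>0$ such that
    \begin{equation}\label{eq:parameters}
        r\sigma>(1-\lambda)(s+\sigma+\varepsilon),\qquad
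        1-\sigma>\theta(s+\sigma+\varepsilon).
    \end{equation}
    Constants may now depend on $\alpha,\beta$ and all these parameters. Let
    $Y$ be a large number satisfying \eqref{eq:admissible}, and put
    $H:=\lfloor Y^\sigma\rfloor$.

    Let $e_1,\ldots,e_r$ be the basis of $\Z\times\Z^s$ given by
    Lemma~\ref{lem:basis}. There are unique $x_1,\ldots,x_r\in[0,1)$ for
    which
    \[
        e_0:=(0,\beta)+x_1e_1+\cdots+x_re_r
    \]
    is an integer point, and $e_0=0$ if $\beta=0$. Define linear polynomials
    $n,\ell_1,\ldots,\ell_s$ by
    \[
        (n(u),\ell(u)):=e_0+u_1e_1+\cdots+u_re_r.
    \]
    Their coefficients are integers of size $O(Y^{s+\varepsilon})$, and their
    linear parts are the rows of a matrix in $\mathrm{GL}_r(\Z)$. The first
    coordinates of $e_1,\ldots,e_r$ are nonnegative and not all zero. For
    $u\in\cB$ we thus have
    \begin{equation}\label{eq:approx}
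        1\le n(u)\ll Y^{s+\sigma+\varepsilon},\qquad
        |n(u)\alpha+\beta-\ell(u)|\ll Y^{\sigma-1}.
    \end{equation}
    By the second inequality in \eqref{eq:parameters}, every $u\in\cB$ gives
    a solution of \eqref{eq:general} when $Y$ is large.

    We check that each of $n,\ell_1,\ldots,\ell_s$ satisfies the hypotheses
    of Theorem~\ref{thm:linear}. Its linear part has coprime coefficients,
    and its constant term vanishes if $\nu=r-1$. Its size $N$ is
    $O(Y^{s+\sigma+\varepsilon})$, so the first inequality in
    \eqref{eq:parameters} gives $H^r\ge N^{1-\lambda}$ for large $Y$. For
    injectivity, let $(n',\ell')\ne0$ be the difference of the values of
    $(n,\ell)$ at two distinct points of $\cB$. Admissibility implies that no
    $\alpha_j$ is zero, so for large $Y$ the estimate \eqref{eq:approx} gives
    \[
        |n'\alpha-\ell'|<\min(1,|\alpha_1|,\ldots,|\alpha_s|).
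    \]
    If $n'=0$, this forces $\ell'=0$, which is impossible. If $\ell_j'=0$ for
    some $j$, it forces $n'=0$. Hence no coordinate of $(n',\ell')$ vanishes,
    and all $r$ polynomials are injective on $\cB$.

    Now apply Lemma~\ref{lem:small} with $g=r$, and apply
    Theorem~\ref{thm:large} to each of the $r$ polynomials. We find that
    $n(u),\ell_1(u),\ldots,\ell_s(u)$ are all $k$-free for
    \[
        \frac{H^r}{\zeta(k)^r}+O\!\left(\frac{H^r}{\log H}\right)
    \]
    points $u\in\cB$. These points give distinct values of $n$. Since $Y$,
    and with it $H$, can be taken arbitrarily large, there are infinitely
    many such $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
    Let $n_i<n_{i+1}$ be consecutive convergent denominators of $\alpha$, and
    take $Y=n_{i+1}-1$. By the best approximation property of convergents,
    \[
        \|h\alpha\|\ge\|n_i\alpha\|>\frac1{2n_{i+1}}\qquad(0<|h|\le Y).
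    \]
    For fixed $\varepsilon>0$ and large $i$, the right-hand side exceeds
    $Y^{-1-\varepsilon}$. So $\alpha$ is admissible. The result is now the
    case $k=2$, $s=1$, $\beta=0$ of Theorem~\ref{thm:general}, because
    $\lambda_{2,1}=1/(3-\sqrt3)=(3+\sqrt3)/6$.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:sums}}\label{app:sums}

For a continuous function $f$ on $[0,1]$, write
\[
    \langle f\rangle:=\nu\int_0^1f(\xi)(1-\xi)^{\nu-1}\,d\xi.
\]
Then $\langle1\rangle=1$ and
$\langle\xi^2\rangle=2/((\nu+1)(\nu+2))=\rho^{-2}$. Putting
$\gamma:=\langle\xi+1/\rho\rangle>0$, we deduce that
\begin{equation}\label{eq:moments}
    \bigl\langle\xi(\xi+1/\rho)\bigr\rangle=\frac\gamma\rho,\qquad
    \bigl\langle(\xi+1/\rho)^2\bigr\rangle=\frac{2\gamma}\rho.
\end{equation}

Group the elements of $\cI$ according to
$\xi=1-|j|_1/E\in\{0,1/E,\ldots,1\}$. For a given $\xi$, the number of
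multi-indices $j$ is
\[
    \binom{E(1-\xi)+\nu-1}{\nu-1}
    =\frac{E^{\nu-1}}{(\nu-1)!}\bigl((1-\xi)^{\nu-1}+O_\nu(1/E)\bigr).
\]
For each of them, $i$ runs over the integers from $0$ to
$kE(\xi+1/\rho)+O(1)$. Comparing the sums over $\xi$ with integrals and using
\eqref{eq:moments}, we obtain, as $E\to\infty$,
\begin{align*}
    \frac{\nu!\,S_1}{E^{\nu+2}}
    &\longrightarrow\frac{k^2}2\bigl\langle(\xi+1/\rho)^2\bigr\rangle
    =\frac{k^2\gamma}\rho,\\
    \frac{\nu!\,S_2}{E^{\nu+2}}
    &\longrightarrow k\bigl\langle\xi(\xi+1/\rho)\bigr\rangle
    =\frac{k\gamma}\rho,\\
    \frac{\nu!\,S_3}{E^{\nu+2}}
    &\longrightarrow k\bigl\langle(1-\xi)(\xi+1/\rho)\bigr\rangle
    =\frac{k\gamma(\rho-1)}\rho.
\end{align*}
Dividing the second and third limits by the first proves the lemma.\qed

\end{document}
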